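\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\title[Non-stationary coupled Sasamoto-Spohn models]{Scaling limit of non-stationary coupled Sasamoto-Spohn models on the torus and on the line}
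\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that weakly asymmetric coupled Sasamoto-Spohn models converge to coupled KPZ and Burgers equations without any stationarity assumption. On the torus, it suffices that the initial heights converge uniformly, which is also necessary. On the whole line, we allow all uniformly continuous heights, Brownian heights, and slopes growing like $|x|^\kappa$ with $\kappa<1/2$. In particular, every coupled KPZ equation satisfying the trilinear condition has a global solution on the line from such data.

The main step is a bound on the speed of propagation which is uniform in the mesh and uses neither a Cole-Hopf transform nor a comparison principle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, model and results}

Butelmann and Moreno Flores \cite{BM} introduced a multi-component version of the Sasamoto-Spohn model \cite{SS}. They proved that, on the torus and at stationarity, it converges to the energy solution of coupled Burgers equations. This work removes both restrictions.

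On the torus, we obtain convergence from every uniformly convergent sequence of initial heights, with no condition on their entropy or H\"older regularity (Theorem \ref{thm:torus}). On the line, we obtain convergence from a class of deterministic or random data which contains the flat, wedge-shaped and Brownian profiles (Theorem \ref{thm:line}). To our knowledge, even the existence of solutions of the limiting system on the line was not known for flat data.

We review the limiting equations in Section \ref{sec:eq}. The model and the results are given in Section \ref{sec:model}.

\subsection{Coupled Burgers and KPZ equations}\label{sec:eq}

The coupled KPZ equations for $h=(h_1,\dots,h_K)$ read
\begin{equation}\label{eq:KPZ}
\partial_th_k=\frac12\partial_x^2h_k+\sum_{i,j=1}^K\Gamma^k_{i,j}\,\partial_xh_i\,\partial_xh_j+\partial_tW_k,\qquad 1\le k\le K,
\end{equation}
where the $\partial_tW_k$ are independent space-time white noises. The slope $u=\partial_xh$ solves the coupled Burgers equations. These systems describe fluctuating lines \cite{EK} and one-dimensional models with several conservation laws \cite{Sp}. Throughout the article we assume the trilinear condition
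\begin{equation*}
\Gamma^k_{i,j}=\Gamma^k_{j,i}=\Gamma^i_{k,j}.
\end{equation*}

On the torus, Funaki and Hoshino \cite{FH} constructed paracontrolled solutions of \eqref{eq:KPZ}, which are global for almost every Brownian initial height. The strong Feller property \cite{HM} extends this to all H\"older continuous heights. Uniqueness of energy solutions was proved in \cite{GP2} on the torus. Gr\"afner, Perkowski and Popat \cite{GPP} later proved it in a framework which allows unbounded domains, for initial laws with a square integrable density with respect to white noise. The microscopic derivations in \cite{BFS,BM,Hay} concern stationary processes.

More is known for $K=1$. The Sasamoto-Spohn model converges on the torus when the initial heights converge in a H\"older norm \cite{GP1}, and on the line at stationarity \cite{JM}. Yang reached continuous initial heights for models with a comparison principle \cite{Y1}. He also treated a large class of lattice models on the line, for initial laws whose density with respect to equilibrium is at most a small power of the scaling parameter \cite{Y2}. That work, like the solution theories on the line in \cite{HL,PR}, relies on the Cole-Hopf transform or on comparison. Neither tool is available for a general system \eqref{eq:KPZ}.

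\subsection{Coupled Sasamoto-Spohn models and main results}\label{sec:model}

We write the model for the height and in macroscopic units. Let $n\ge2$ and $\ep=1/n$. A \emph{field} is a map $f:\ep\Z\to\R^K$. We set
\[
f^+(x)=f(x+\ep),\qquad \nabla f(x)=\frac{f(x)-f(x-\ep)}{\ep},\qquad \nabla^*f=-(\nabla f)^+,\qquad \Delta=-\nabla\nabla^*.
\]
Let $G$ be the symmetric bilinear map on fields determined by
\[
G(u,u)_k=\sum_{i,j=1}^K\Gamma^k_{i,j}\Big\{\theta^k_{i,j}\,\frac{u_iu_j+u_i^+u_j^+}{2}+(1-\theta^k_{i,j})\,\frac{u_iu_j^++u_i^+u_j}{2}\Big\}.
\]
Here $\theta^k_{i,j}=1$ if exactly one of $i,j$ equals $k$, $\theta^k_{i,j}=0$ if $i=j\neq k$, and $\theta^k_{i,j}=2/3$ otherwise. The model is
\begin{equation}\label{eq:model}
dh_t=\Big(\frac12\Delta h_t+G(u_t,u_t)-c_n\Big)dt+dW_t,\qquad u_t=\nabla h_t,\qquad (c_n)_k=\frac{2n}{3}\Gamma^k_{k,k},
\end{equation}
where the $\sqrt\ep\,W(x)$, $x\in\ep\Z$, are independent standard Brownian motions in $\R^K$. The variables $n^{-1/2}u_{t/n^2}(j/n)$ form exactly the coupled Sasamoto-Spohn model of \cite{BM} with asymmetry $n^{-1/2}$. The fluctuation field of \cite{BM} is $\varphi\mapsto\ep\sum_xu_t(x)\varphi(x)$, so it converges whenever the heights do.

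Heights are extended to $\R$ by linear interpolation, and we call such functions \emph{lattice heights}. Laws of paths are measures on $C([0,\infty)\times\R;\R^K)$, with the topology of locally uniform convergence.

For $L\in\N$, let $\mathcal C_L$ be the set of continuous $f:\R\to\R^K$ such that $f(x+L)-f(x)=L\nu$ for some constant $\nu\in\R^K$, the \emph{tilt} of $f$. The model with period $L$ is obtained by taking $h_0\in\mathcal C_L$ and repeating the noise of $(0,L]$ periodically. Its law when $h_0=f$ is denoted by $\PP^{n,L}_f$. The stationary energy solution mentioned below is recalled in Section \ref{sec:ES}.

\begin{theorem}\label{thm:torus}
For each $L\in\N$ there is a weakly continuous Markov family $(\bP^L_f)_{f\in\mathcal C_L}$ such that
\[
\PP^{n,L}_{f_n}\longrightarrow\bP^L_f
\]
whenever the lattice heights $f_n\in\mathcal C_L$ converge to $f$ uniformly on $[0,L]$. It is the only weakly continuous family which commutes with the addition of constants and disintegrates the stationary energy solution with respect to its initial height.
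\end{theorem}

On the line, a condition at infinity is needed. Let $\osc_r(f;U)$ be the supremum of $|f(x)-f(y)|$ over $x,y\in U$ with $|x-y|\le r$, and let $\osc_r(f)=\osc_r(f;\R)$. For $\kappa>0$ and $R\geq 1$, set
\[
\omega_\kappa(f,R)=\sup_{R'\ge R}\osc_{(R')^{-\kappa}}\big(f;[-R',R']\big),\qquad
\mathcal U_\kappa=\Big\{f\text{ continuous}:\lim_{R\to\infty}\omega_\kappa(f,R)=0\Big\}.
\]
The vector space $\mathcal U_\kappa$ contains all uniformly continuous functions, almost every Brownian path, and all $f\in C^1$ with $f'(x)=o(|x|^\kappa)$. When $L$ is a power of two, $f^L$ denotes the element of $\mathcal C_L$ which agrees with $f$ on $[-L/2,L/2]$.

\begin{theorem}\label{thm:line}
Let $0<\kappa<1/2$.
\begin{enumerate}
\item For each $n$ and each lattice height $f\in\mathcal U_\kappa$, the infinite system \eqref{eq:model} with $h_0=f$ has a unique solution such that, almost surely, $\int_0^T\max_{|x|\le R}|u_t(x)|^2dt=o(R^2)$ as $R\to\infty$ for all $T$. We denote its law by $\PP^n_f$.
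\item For each $f\in\mathcal U_\kappa$, the limit $\bP_f=\lim_{L\to\infty}\bP^L_{f^L}$ exists. If the lattice heights $f_n$ converge to $f$ locally uniformly and $\sup_n\omega_\kappa(f_n,R)\to0$ as $R\to\infty$, then
\[
\PP^n_{f_n}\longrightarrow\bP_f .
\]
\item Let $\mathcal U=\bigcap_{\kappa'>0}\mathcal U_{\kappa'}$. Then $\bP_f(h_t\in\mathcal U)=1$ for all $f\in\mathcal U$ and $t\geq0$, and $(\bP_f)_{f\in\mathcal U}$ is a Markov family.
\end{enumerate}
\end{theorem}

The lattice interpolations $f_n$ of a continuous function $f$ satisfy
\begin{equation}\label{eq:interp}
\omega_\kappa(f_n,R)\le6\,\omega_\kappa(f,R),
\end{equation}
so every $f\in\mathcal U_\kappa$ is reached in (2). The limits solve \eqref{eq:KPZ} in the following sense.

\begin{theorem}\label{thm:eq}
Let $h$ have one of the laws $\bP^L_f$ or $\bP_f$, and let $u_t^\lambda(x)=\lambda^{-1}(h_t(x)-h_t(x-\lambda))$. Then $h_0=f$, and there is a cylindrical Wiener process $W$, periodic in the first case, whose increments are independent of the past of $(h,W)$ and such that
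\begin{multline*}
h_{k,t}(\varphi)-h_{k,s}(\varphi)=\frac12\int_s^th_{k,\sigma}(\varphi'')\,d\sigma+W_{k,t}(\varphi)-W_{k,s}(\varphi)\\
+\lim_{\lambda\to0}\sum_{i,j}\Gamma^k_{i,j}\int_s^t\!\!\int_\R\Big(u^\lambda_{i,\sigma}u^\lambda_{j,\sigma}-\frac{\one_{i=j}}{\lambda}\Big)\varphi\,dx\,d\sigma
\end{multline*}
for all $k$, $0<s<t$ and $\varphi\in C_c^\infty(\R)$. The limit is in probability.
\end{theorem}

\begin{remark}\label{rk:random}
Both convergence statements extend to random data, independent of the noise, such that $f_n\to f$ in law. On the line, the condition at infinity becomes
\begin{equation}\label{eq:random}
\lim_{R\to\infty}\sup_n\PP\big(\omega_\kappa(f_n,R)>\gamma\big)=0\qquad\text{for all }\gamma>0.
\end{equation}
This is proved in Section \ref{sec:limit}. By \eqref{eq:interp}, it covers the stationary model on $\Z$, whose convergence was left open in \cite[Remark 2]{BM}. No uniqueness theorem on the line is used.
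\end{remark}

\begin{remark}
The hypothesis of Theorem \ref{thm:torus} is necessary for its conclusion. Theorem \ref{thm:line} cannot hold for any $\kappa>1$: for $K=1$ and $\Gamma>0$, the Cole-Hopf solution started from $f(x)=x^2$ explodes in finite time. We do not settle the range $1/2\le\kappa\le1$. Also, $\bP_f$ is characterized by continuity and periodization, and we do not claim that the identity in Theorem \ref{thm:eq} alone determines it.
\end{remark}

\subsection{Structure of the article}

Section \ref{sec:ES} states the stationary result which we use. Section \ref{sec:process} collects basic properties of the model, including a deterministic estimate for the linear equation solved by the difference of two solutions. Section \ref{sec:dyn} shows that at stationarity, outside an event of probability $e^{-H}$, the slope is a field of typical size plus an error of size about $\sqrt H$ in $L^q_tL^\infty_x$, with $q$ slightly above $4$. Such a slope transports perturbations at speed at most about $\sqrt H$.

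In Section \ref{sec:noneq} we show that starting from $f^L$, with $f\in\mathcal U_\kappa$, costs $H\approx L^{1+2\kappa}$. For $\kappa<1/2$ the speed is therefore $o(L)$, and the bulk does not feel the period. The theorems are deduced in Section \ref{sec:limit}. The two appendices contain the proofs of the linear estimate and of some Gaussian bounds.

\subsection{General notations}

Since $\omega_\kappa$ decreases with $\kappa$, we may fix $\kappa\in[1/3,1/2)$. We also fix $T\ge1$ and set
\[
\delta=10^{-3}\Big(\frac12-\kappa\Big),\qquad\alpha=\frac12-\delta,\qquad\beta=\frac12+2\delta,\qquad\frac2q=2\alpha-\beta=\frac12-4\delta .
\]
Constants $C,c>0$ may depend on $K,\Gamma,\kappa,T$, but not on the mesh, the period or the initial data. The letter $r$ denotes a scale smaller than such a constant, and
\[
\Theta=r^{-410\delta}\le r^{-1/10}.
\]
Whenever $r$ appears, periods are assumed to be at most $r^{-3}$. An event holds \emph{with overwhelming probability} if its complement has probability at most $C_pr^p$ for every $p$.

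A \emph{block} $I$ is a set of consecutive sites, $|I|=\ep\,\#I$, and $\int_If=\ep\sum_{x\in I}f(x)$. For $z=(t,x)$ and $z'=(t',x')$, let
\[
d(z,z')=\max\{|t-t'|^{1/2},|x-x'|,\ep\},\qquad\ell(t)=\max\{\sqrt t,\ep\},\qquad|f|_*^2=|f|^2+|f^+|^2.
\]
Vectors $e\in\R^K$ are identified with constant fields. The kernel $p_t$ of $P_t=e^{t\Delta/2}$ satisfies the classical bounds
\begin{equation}\label{eq:heat}
|\nabla^jp_t(x)|\le C_j\,\ell(t)^{-1-j}e^{-3|x|/\ell(t)},
\end{equation}
obtained by shifting the contour in its Fourier integral. With a cutoff, they give the usual interior derivative estimates for the discrete heat equation, uniformly in the mesh. We write $\|\cdot\|_p$ for $L^p$ norms of random variables.

\section{Energy solutions and the stationary limit}\label{sec:ES}

Energy solutions were introduced in \cite{GJ} and refined in \cite{GuJ}. A stationary energy solution of the coupled Burgers equations is a white noise at each time. Its mollified nonlinearity converges after integration in time, with an $L^2$ bound called the energy estimate. Finally, the process and its time reversal solve the martingale problems with coefficients $\Gamma$ and $-\Gamma$ respectively. See \cite[Section 2]{BM} for the full definition, which we use only through the next theorem.

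Let $E_L$ be the space of $L$-periodic fields, with scalar product $\langle f,g\rangle=\int_{(0,L]}f\cdot g$ and norm $\|\cdot\|$. Let $\mu$ be the standard Gaussian measure on $E_L$.

\begin{theorem}[{\cite[Theorem 1.2]{BM}}]\label{thm:BM}
Fix $L$ and let $u_0$ have law $\mu$. As $n\to\infty$, the fluctuation field converges in law in $C([0,T],\mathcal S'(\R/L\Z)^K)$ to the unique stationary energy solution.
\end{theorem}

This is stated in \cite{BM} for $L=1$. The general case is the same statement with $nL$ sites and coefficients $\sqrt L\,\Gamma$.

We attach a height to the energy solution as follows. We set $h_0(0)=0$, and we let the spatial average of $h$ move by the time integral of the averaged renormalized nonlinearity, plus an independent Brownian motion of variance $1/L$. Corollary \ref{cor:stat} shows that this is well defined. The law of this height is denoted by $\bP^L_{\rm st}$.

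\section{Coupled Sasamoto-Spohn processes}\label{sec:process}

\subsection{Invariant measures and the martingale decomposition}

By \cite[Lemma 3.3]{BM}, $\langle u,\nabla G(u,u)\rangle=\dv_u\nabla G(u,u)$ on $E_L$. The two sides are homogeneous of different degrees, so both vanish. In particular, periodic solutions do not explode.

The tilt is conserved. Hence the measure $\mu_\nu$, obtained by conditioning $\mu$ to have spatial average $\nu$, is invariant. The time reversal of the corresponding stationary slope solves the same equation with $-G$ in place of $G$. We write $\PP_\nu$ for the law of the solution with $u_0\sim\mu_\nu$ and $h_0(0)=0$.

The next lemma is a form of the Lyons-Zheng decomposition \cite{LZ}, known in this context as the It\^o trick \cite{GuJ}.

\begin{lemma}\label{lem:FB}
Let $V:[s,t]\times E_L\to E_L$ be smooth and let $\mathcal DV=\langle u,\nabla V\rangle-\dv_u(\nabla V)$. Under $\PP_\nu$, for $p\ge2$,
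\begin{equation*}
\E\exp\int_s^t\big(\mathcal DV-2\|V\|^2\big)d\sigma\le1,\qquad
\Big\|\int_s^t\mathcal DV\,d\sigma\Big\|_p\le C\sqrt{p(t-s)}\,\sup_\sigma\big\|\,\|V\|\,\big\|_p,
\end{equation*}
where the integrands are evaluated at $(\sigma,u_\sigma)$.
\end{lemma}

\begin{proof}
Subtracting the spatial average of $V$ preserves $\mathcal DV$ and decreases $\|V\|$. We may thus write $V=\nabla^*U$. Then
\[
\int_s^t\langle U,\circ\,du\rangle=M-\frac12\int_s^t\mathcal DV\,d\sigma+\int_s^t\langle U,\nabla G(u,u)\rangle\,d\sigma,\qquad M=\int_s^t\langle V,dW\rangle .
\]
The Stratonovich integral and the last term change sign under time reversal. Adding the two identities gives $\int_s^t\mathcal DV\,d\sigma=M+\hat M$. Here $\hat M$ is the terminal value of a backward local martingale, and both quadratic variations equal $\int_s^t\|V\|^2d\sigma$. The first claim follows from the Cauchy-Schwarz inequality and $\E e^{2M-2\langle M\rangle}\le1$. The second follows from the Burkholder-Davis-Gundy inequality.
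\end{proof}

\subsection{The Gaussian part}

We extend the periodic noise to times $t\ge-1$ and define
\[
\cH_t=\int_{-1}^tP_{t-s}\,dW_s,\qquad X=\nabla\cH,\qquad\zeta_t=\int_{-1}^tP_{t-s}\nabla X_s\,ds .
\]
The matrix field $Z$ given by $Ze=G(\zeta,e)$ satisfies
\begin{equation}\label{eq:Z}
(\partial_t-\tfrac12\Delta)Ze=\nabla G(X,e),\qquad e\in\R^K.
\end{equation}
For any pair $(X,Z)$ and any block $I$ with first site $x$, we define the matrix $\A_t(I)$ by
\begin{equation}\label{eq:area}
\A_t(I)e=\int_IG\big(X_t,(Z_t-Z_t(x))e\big).
\end{equation}

\begin{lemma}\label{lem:gauss}
With overwhelming probability, there is a function $m_0$ with $\|m_0\|_{L^q[-1,T]}\le r^{-\delta}$ such that, at times in $[-1,T]$ and for $d(z,z')\le1$ and $|I|\le1$,
\begin{equation}\label{eq:gauss}
|\cH|\le r^{-\delta},\quad|\cH(z)-\cH(z')|+|Z(z)-Z(z')|\le r^{-\delta}d(z,z')^\alpha,\quad|\A_t(I)|\le m_0(t)|I|^{2\alpha}.
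\end{equation}
\end{lemma}

See Appendix \ref{app:gauss} for the proof.

\subsection{The difference of two solutions}

At sites where two solutions $h,h'$ have the same noise, $g=h-h'$ solves
\begin{equation}\label{eq:lin}
\partial_tg=\tfrac12\Delta g+G(b+a,\nabla g)
\end{equation}
for any decomposition $u+u'=b+a$. The field $b$ will carry the roughness due to the noise, and $a$ the roughness due to the initial data. All fields below are continuous in time.

\begin{definition}\label{def:small}
Let $\rho\ge\ep$, let $J$ be a time interval with $|J|\le\rho^2$, and let $U$ be a possibly infinite block. We say that $b$ is \emph{$(\eta,\rho)$-small on $J\times U$} if there are a pair $(X,Z)$ satisfying \eqref{eq:Z} and a function $m\ge0$ with $\int_Jm^q\le\eta^q\rho^2$ such that
\[
|Z(z)-Z(z')|\le\eta\Big(\frac{d(z,z')}{\rho}\Big)^\alpha,\quad\Big|\int_IX_t\Big|\le\eta\lambda^\alpha,\quad|\A_t(I)|+\Big|\int_I(b_t-X_t)\Big|\le\eta\lambda^\beta+m(t)\lambda^{2\alpha}
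\]
for all $z,z'\in J\times U$ with $d(z,z')\le\rho$, all $t\in J$ and all blocks $I\subset U$ with $\lambda=|I|/\rho\le1$.
\end{definition}

For $J=[t_1,t_2]$, we measure $a$ through
\[
[a]_J(t,x)=\ell(t-t_1)|a_t(x)|+\Big(\int_{t_1}^tP_{t-s}|a_s|_*^2(x)\,ds\Big)^{1/2},\qquad[a]_J=\sup_{J\times\ep\Z}[a]_J(t,x).
\]
This is a version of the scale invariant norm of Koch and Tataru \cite{KT}. It allows for heights with no H\"older regularity, a difficulty also addressed for scalar periodic equations in \cite{SSt}.

\begin{proposition}\label{prop:lin}
There are constants $\eta\in(0,1/2)$ and $C$ with the following property. Let $b$ be $(\eta,\rho)$-small on $J\times U$, let $[a]_J\le\eta$, and let $g$ solve \eqref{eq:lin} on $J\times U$. Let $w(x)=e^{|x-x_0|/\rho}$ and assume that $S=\sup_{J\times U}|g|/w$ is finite. Let $B$ be the same supremum restricted to the points where $t=t_1$ or $\dist(x,\ep\Z\setminus U)<3\rho$. Then $S\le CB$. If $U=\ep\Z$, then also $[\nabla g]_J(t,x)\le CBw(x)$.
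\end{proposition}

The proof is in Appendix \ref{app:lin}. Until then, $\eta$ denotes this constant.

\section{Dynamical estimates}\label{sec:dyn}

In the first two subsections we work under $\PP_\nu$, times lie in $[0,T+1]$, and $\Lambda=L(1+|\nu|)^2$.

\subsection{The second order Boltzmann-Gibbs principle}

We need the principle of \cite{GJ,BM} with all moments. For $\lambda\in\ep\N$ with $\lambda\le1$, let $u^\lambda(x)=\lambda^{-1}(h(x)-h(x-\lambda))$ and
\[
\cG^\lambda=G(u^\lambda,u^\lambda)-\int G(u^\lambda,u^\lambda)\,d\mu .
\]
Note that $\cG^\ep=G(u,u)-c_n$.

\begin{lemma}
For $p\ge2$ and smooth deterministic $\phi:[s,t]\to E_L$,
\begin{align}
\Big\|\int_s^t\langle\cG^\ep_\sigma-\cG^\lambda_\sigma,\phi_\sigma\rangle\,d\sigma\Big\|_p&\le Cp\Lambda\sqrt{\lambda(t-s)}\,\sup_\sigma\|\phi_\sigma\|,\label{eq:BG1}\\
\Big\|\int_s^t\langle\cG^\ep_\sigma,\phi_\sigma\rangle\,d\sigma\Big\|_p&\le Cp\Lambda(t-s)^{3/4}\sup_\sigma\|\phi_\sigma\|.\label{eq:BG2}
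\end{align}
\end{lemma}

\begin{proof}
By telescoping, $u-u^\lambda=\mathsf k*\nabla^*u$, where $|\mathsf k|\le1$ and $\mathsf k$ is supported in a block of length $\lambda$. Therefore
\[
\langle G(u,u)-G(u^\lambda,u^\lambda),\phi\rangle=\langle G(u+u^\lambda,\mathsf k*\nabla^*u),\phi\rangle=\langle u,\nabla V\rangle .
\]
Each component of $V(x)$ is a fixed linear combination of the sums $\ep\sum_y\mathsf k(y-x)\phi_i(y)(u+u^\lambda)_j(y)$, with some arguments shifted by $\ep$. Since $V$ is linear in $u$, $\dv_u(\nabla V)$ is the $\mu$-expectation of $\langle u,\nabla V\rangle$. Thus $\mathcal DV=\langle\cG^\ep-\cG^\lambda,\phi\rangle$.

The covariance operator of $u+u^\lambda$ is at most $4$ and its mean is $2\nu$. So $V$ is Gaussian with $\E\|V\|^2\le C(1+|\nu|)^2\lambda\|\phi\|^2$, and \eqref{eq:BG1} follows from Lemma \ref{lem:FB}.

Under $\mu$, the field $\cG^\lambda$ has variance at most $C\lambda^{-2}$ and range of dependence $2\lambda$. Hence $\|\langle\cG^\lambda,\phi\rangle\|_2\le C\lambda^{-1/2}\|\phi\|$. A sample of $\mu_\nu$ is obtained from a sample $u$ of $\mu$ by adding the constant $e=\nu-L^{-1}\int_{(0,L]}u$. This adds $\langle G(e,2u^\lambda+e),\phi\rangle$, whose $L^2$ norm is at most $C\Lambda\|\phi\|$. By hypercontractivity, $\|\langle\cG^\lambda,\phi\rangle\|_p\le Cp\Lambda\lambda^{-1/2}\|\phi\|$ under $\mu_\nu$.

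If $t-s\le\ep^2$, this gives \eqref{eq:BG2} with $\lambda=\ep$. Otherwise, combine it with \eqref{eq:BG1} for $\lambda$ comparable to $\sqrt{t-s}$.
\end{proof}

Let $Y_t=\int_0^t\nabla P_{t-s}\cG^\ep_s\,ds$.

\begin{corollary}\label{cor:stat}
Let $p\ge2$, $|x-y|\le1$, and $\psi=\nabla\Psi$ with $\Psi\in E_L$ and $\|\psi\|=1$. Then
\begin{align}
\|h_t(x)-h_s(y)\|_p&\le Cp\Lambda\big(|t-s|^{1/4}+|x-y|^{1/2}\big),\label{eq:holder}\\
\|\langle Y_t,\psi\rangle\|_p&\le Cp\Lambda\|\Psi\|^{1/2}.\label{eq:Y}
\end{align}
Moreover, if $L$ is fixed, $u_0\sim\mu$ and $h_0(0)=0$, the law of $h$ converges to $\bP^L_{\rm st}$.
\end{corollary}

\begin{proof}
At a fixed time, $h$ is a discrete Brownian bridge with drift $\nu$. This bounds the space increments, and also $P_{t-s}h_s-h_s$. The periodized heat kernel has norm at most $C\sigma^{-1/4}$ at time $\sigma$. In Duhamel's formula, the noise thus contributes $C\sqrt p\,|t-s|^{1/4}$. By \eqref{eq:BG2} on dyadic time intervals, the nonlinearity contributes $Cp\Lambda|t-s|^{1/2}$. This proves \eqref{eq:holder}.

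Similarly, $\|\nabla^*P_\sigma\psi\|\le C\min\{\sigma^{-1/2},\|\Psi\|\sigma^{-1}\}$. The sum of $\min\{\sigma^{1/4},\|\Psi\|\sigma^{-1/4}\}$ over dyadic $\sigma$ is at most $C\|\Psi\|^{1/2}$, which proves \eqref{eq:Y}.

Under $\mu$ the tilt is Gaussian, so \eqref{eq:holder} gives tightness. The slope converges by Theorem \ref{thm:BM}. For $e\in\R^K$,
\[
\langle h_t-h_0,e\rangle=\int_0^t\langle\cG^\ep_s,e\rangle\,ds+\langle W_t-W_0,e\rangle ,
\]
and the last term is a Brownian motion independent of $u$. By \eqref{eq:BG1}, replacing $\cG^\ep$ by $\cG^\lambda$ produces an error $O(\sqrt\lambda)$, uniformly in $n$. Letting $n\to\infty$ and then $\lambda\to0$ identifies the limit.
\end{proof}

\subsection{The dissipation estimate}

Split $(0,L]$ into two blocks whose cardinalities differ by at most one, and iterate. Each block with at least two sites carries a Haar function: it is constant on both halves, has sum zero and has norm one. Multiplying by the coordinate vectors of $\R^K$, we get an orthonormal basis of the fields of average zero.

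Let $\mathcal B_j$ be the $j$-th generation of this basis and $\lambda_j=2^{-j}L$. Then $\#\mathcal B_j\le K2^j$. Each $\psi\in\mathcal B_j$ satisfies $|\psi|\le C\lambda_j^{-1/2}$ and $\psi=\nabla\Psi$, with $\Psi$ supported in the same block and $\|\Psi\|\le C\lambda_j$. The primitives $\Psi$ of one generation are orthogonal. For $\psi\in\mathcal B_j$, we record the unusually large coefficients:
\[
c_\psi(t)=\begin{cases}|\langle u_t,\psi\rangle|\,\one\{|\langle u_t,\psi\rangle|>r^{-\delta}\}&\text{if }\lambda_j\ge r^{100},\\[2pt]
|\langle Y_t,\psi\rangle|\,\one\{|\langle Y_t,\psi\rangle|>\lambda_j^{1/4}\}&\text{if }\lambda_j<r^{100},\end{cases}
\qquad m_1(t)=\sum_j\lambda_j^{-1/2}\max_{\psi\in\mathcal B_j}c_\psi(t).
\]
Let $\mathcal E_H$ be the set of paths such that
\[
\|m_1\|_{L^q[0,T+1]}\le r^{-401\delta}\sqrt H,\qquad\osc_1(h_0)+\sup_{t\le T+1,\;x}|h_t(x)-h_0(x)|\le r^{-15}.
\]

\begin{proposition}\label{prop:diss}
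If $|\nu|\le1/r$ and $r^{-\delta}\le H\le r^{-6}$, then $\PP_\nu(\mathcal E_H^c)\le e^{-H}$.
\end{proposition}

\begin{proof}
We have $\Lambda\le4r^{-5}$. By \eqref{eq:holder} and Kolmogorov's chaining, the second quantity defining $\mathcal E_H$ has $L^p$ norm at most $Cp\Lambda L\le Cpr^{-8}$ for $p\ge16$. Taking $p=2H$, it exceeds $r^{-15}$ with probability at most $e^{-2H}$.

Next, let $\lambda=\lambda_j<r^{100}$. By \eqref{eq:Y},
\[
\PP_\nu(c_\psi(t)\ne0)\le C\exp(-c\lambda^{-1/4}r^5)\le C\exp(-c\lambda^{-1/8}r^{-7}).
\]
Both $\#\mathcal B_j$ and $\|c_\psi(t)\|_{2q}$ are bounded by powers of $1/\lambda$. By the Cauchy-Schwarz inequality, the contribution of all these generations to $m_1$ has norm at most $\exp(-r^{-7})$ in $L^q(\PP_\nu\otimes dt)$. Its norm in $L^q(dt)$ therefore exceeds $1$ with probability at most $e^{-2H}$.

Finally, let $\lambda=\lambda_j\ge r^{100}$ and $a_\psi=\langle u,\psi\rangle$. These variables are standard Gaussians at each time. Set
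\[
D=\exp(r^{-2\delta}/4),\qquad\varsigma(a)=\frac{1}{1+De^{-a^2/4}},\qquad\chi(a)=a\varsigma(a),\qquad V=\theta\sum_{\psi\in\mathcal B_j}\chi(a_\psi)\Psi .
\]
We take $\theta=c\lambda^{-2}$, with $c$ so small that $2\|V\|^2\le\frac\theta4\sum_\psi\chi(a_\psi)^2$. We have $\mathcal DV=\theta\sum_\psi(a_\psi\chi(a_\psi)-\chi'(a_\psi))$. Since $\chi'\le(1+a^2/2)\varsigma$ and $\chi^2\le a^2\varsigma$,
\[
\mathcal DV-2\|V\|^2\ge\theta\sum_\psi\varsigma(a_\psi)\Big(\frac{a_\psi^2}{4}-1\Big)\ge\frac{\theta}{16}\sum_\psi c_\psi^2-\frac{3\theta\,\#\mathcal B_j}{D}.
\]
Here we used that $\varsigma\ge1/2$ for $|a|>r^{-\delta}$ and $\varsigma\le3/D$ for $|a|\le2$. The last term is at most $1$ for small $r$. By Lemma \ref{lem:FB}, outside an event of probability $e^{-2H}$,
\begin{equation}\label{eq:diss}
\int_0^{T+1}\sum_{\psi\in\mathcal B_j}c_\psi^2\,dt\le C\lambda^2H .
\end{equation}
The variable $\int_0^{T+1}\sum_\psi|a_\psi|^q\one\{a_\psi^2>16H\}dt$ has expectation at most $C\#\mathcal B_je^{-4H}$. As $H\ge r^{-\delta}$, it exceeds $\lambda^2$ with probability at most $e^{-2H}$. Together with \eqref{eq:diss}, this gives $\int\sum_\psi c_\psi^q\,dt\le C\lambda^2H^{q/2}$.

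This generation thus contributes at most $C\lambda^{2/q-1/2}\sqrt H=C\lambda^{-4\delta}\sqrt H$ to $\|m_1\|_{L^q}$. There are $O(\log(1/r))$ such generations, and their contributions sum to at most $Cr^{-400\delta}\sqrt H$. A union bound concludes.
\end{proof}

\subsection{Regularity of the slope}

The next two lemmas are pathwise and assume \eqref{eq:gauss}. A periodic solution is called \emph{$R$-regular on $J$} if, for some $m$ with $\|m\|_{L^q(J)}\le R$,
\begin{equation}\label{eq:reg}
\Big|\int_I(u_t-X_t)\Big|\le\Theta|I|^\beta+m(t)|I|,\qquad t\in J,\quad|I|\le1.
\end{equation}

\begin{lemma}\label{lem:reg}
Let $t_1\in[-1,1/2]$. If $(h_{t_1+t})_{t\ge0}\in\mathcal E_H$ and the tilt satisfies $|\nu|\le\sqrt H$, then $h$ is $\Theta\sqrt H$-regular on $[t_1+r^3,T]$.
\end{lemma}

\begin{proof}
Let $Y$, $c_\psi$ and $m_1$ refer to the shifted path, at time $t-t_1$. We claim that
\begin{equation}\label{eq:coef}
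|\langle u_t-X_t,\psi\rangle|\le c_\psi+Cr^{-301\delta}\lambda_j^{2\delta},\qquad\psi\in\mathcal B_j.
\end{equation}
If $\lambda_j\ge r^{100}$, this holds because $|\langle u_t,\psi\rangle|\le c_\psi+r^{-\delta}$ and, by \eqref{eq:gauss}, $|\langle X_t,\psi\rangle|\le Cr^{-101\delta}$. If $\lambda_j<r^{100}$, we write
\[
u_t-X_t=Y+\nabla P_{t-t_1}(h_{t_1}-\cH_{t_1}).
\]
By \eqref{eq:heat}, the last term is bounded by $Cr^{-17}$. Its coefficient is then at most $C\lambda_j^{1/2}r^{-17}\le\lambda_j^{1/4}$, and \eqref{eq:coef} follows.

For a given block $I$, at most $2K$ elements of $\mathcal B_j$ have $\int_I\psi\ne0$. They satisfy $|\int_I\psi|\le C\min\{\lambda_j^{1/2},|I|\lambda_j^{-1/2}\}$. Summing over $j$ gives
\[
\Big|\int_I(u_t-X_t)\Big|\le Cr^{-301\delta}|I|^\beta+(|\nu|+Cm_1)|I|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:small}
Let $\ep\le\rho\le r$ and $J\subset[0,T]$. Assume that $|\int_I(b_t-2X_t)|\le3\Theta|I|^\beta+m(t)|I|$ for $t\in J$ and $I\subset U$ with $|I|\le1$.
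\begin{enumerate}
\item If $\|m\|_{L^q(J)}\le2\Theta^2$, then $b$ is $(\eta,\rho)$-small on $J'\times U$ for every interval $J'\subset J$ with $|J'|\le\rho^2$.
\item If $\|m\|_{L^q(J)}\le2/\rho$, then $J$ splits into at most $C\rho^{-2}$ intervals $J'$ such that $b$ is $(\eta,\rho)$-small on each $J'\times U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the pair $(2X,2Z)$ and the function $\tilde m=\rho m+4\rho^{2\alpha}m_0$. The three bounds of Definition \ref{def:small} hold since $3\Theta\rho^\alpha\le\eta$. In case (1), $\|\tilde m\|_{L^q}\le C\Theta^2\rho^{2\alpha}=C\Theta^2\rho^\beta\rho^{2/q}\le\eta\rho^{2/q}$. In case (2), $\|\tilde m\|_{L^q}\le3$. We then start a new interval whenever the length reaches $\rho^2$ or the integral of $\tilde m^q$ reaches $\eta^q\rho^2$.
\end{proof}

\section{Estimates out of equilibrium}\label{sec:noneq}

Let $\bar h$ be the periodic solution started at time $-1$ with a slope of law $\mu_0$, independent of the noise. Let $\eta_0\in(0,1)$ be the constant chosen in the next lemma. We denote by $\Omega_r$ the event on which \eqref{eq:gauss} holds, $(\bar h_{t-1})_{t\ge0}\in\mathcal E_{r^{-\delta}}$ and $\osc_r(\bar h_0)\le\eta_0$.

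This event has overwhelming probability by Lemma \ref{lem:gauss}, Proposition \ref{prop:diss} and Gaussian tail bounds. On $\Omega_r$, the solution $\bar h$ is $\Theta^2$-regular on $[0,T]$ by Lemma \ref{lem:reg}.

\subsection{The initial layer}

\begin{lemma}\label{lem:layer}
There are constants $\eta_0,c_0\in(0,1)$ such that the following holds on $\Omega_r$, with $\tau=c_0r^2$. Let $h$ have the same period and noise as $\bar h$, let $\osc_r(h_0)\le7\eta_0$, and let $g=h-\bar h$. Then $|g_t-g_0|\le C$ for $t\le\tau$, and
\[
[\nabla g]_{[0,\tau]}\le\eta/6\quad\text{if }\ep\le r,\qquad\quad\sup_{t\le\tau}\big(|u_t|+|\bar u_t|\big)\le C/r\quad\text{if }\ep>r.
\]
\end{lemma}

\begin{proof}
Let $\ep\le r$. The function $g$ solves \eqref{eq:lin} with $b=2\bar u$ and $a=\nabla g$. By Lemma \ref{lem:small}(1), $b$ is $(\eta,r)$-small on $[0,\tau]\times\ep\Z$. The quantity $[\nabla g]_{[0,t_0]}$ is continuous in $t_0$ and is at most $8\eta_0$ for $t_0=0$. As long as it is at most $\eta$, Proposition \ref{prop:lin} applies to $g-g_0(x_0)$ with $B\le C\eta_0$, for every site $x_0$. Evaluating the conclusion at $x_0$ gives
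\[
\sup_{t\le t_0}|g_t-g_0|+[\nabla g]_{[0,t_0]}\le C\eta_0 .
\]
We choose $\eta_0$ so that $(C+8)\eta_0\le\eta/6$ and conclude by continuity.

Let $\ep>r$. Then $|X|\le r^{-\delta}\ep^{\alpha-1}\le1/r$. Since $h_0$ is affine between sites, $v=u-X$ satisfies $|v_0|\le8/r$. It solves $\partial_tv=\frac12\Delta v+\nabla G(v+X,v+X)$, so $|\partial_tv|\le Cr^{-3}$ as long as $\sup|v|\le9/r$. For small $c_0$, this gives $|u|\le10/r$ up to time $\tau$. The same holds for $\bar u$, and then $|\partial_tg|\le Cr^{-2}$.
\end{proof}

\subsection{The change of measure}

We now transfer stationary estimates to deterministic data. We use a coupling by change of measure, as in \cite{ATW}; see also \cite{HM}.

\begin{proposition}\label{prop:gir}
There is a constant $C_0\ge1$ with the following property. Let $h_0\in\mathcal C_L$ be deterministic with $\osc_r(h_0)\le\eta_0$. Then its tilt satisfies $|\nu|\le1/r$. If $\mathcal A$ is a measurable set of paths, invariant under the addition of constants, with $\PP_\nu(\mathcal A)\le\exp(-C_0Lr^{-2})$, then $(h_{\tau/2+t})_{t\ge0}\notin\mathcal A$ with overwhelming probability.
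\end{proposition}

\begin{proof}
The average $\tilde h(x)=r^{-1}\int_x^{x+r}h_0(y)dy$ is within $\eta_0$ of $h_0$, has tilt $\nu$, and is $r^{-1}$-Lipschitz. In particular $|\nu|\le1/r$. Let $\pi$ be the law of the height $h_0'$ with slope distributed as $\mu_\nu$ and $h_0'(0)=h_0(0)$. Let $\mathcal O=\{\sup|h_0'-h_0|\le3\eta_0\}$.

A Brownian bridge of length $L$ stays within $\eta_0$ of zero with probability at least $e^{-CL}$. This event is symmetric, and the shift $\tilde h(x)-\tilde h(0)-\nu x$ has squared Cameron-Martin norm at most $Lr^{-2}$. Hence
\begin{equation}\label{eq:ball}
\pi(\mathcal O)\ge\exp(-CLr^{-2}).
\end{equation}

Fix $h_0'\in\mathcal O$, so that $\osc_r(h_0')\le7\eta_0$. Let $h'$ be the solution from $h_0'$ with the same noise as $h$, and let $g=h'-h$. Let $\theta(t)$ equal $1$ on $[0,\tau/4]$, equal $0$ on $[\tau/2,\infty)$, and be affine in between. Then $h+\theta g$ starts from $h_0'$ and agrees with $h$ after time $\tau/2$. It solves \eqref{eq:model} with the additional drift
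\[
F=\dot\theta\,g+\theta(1-\theta)\,G(\nabla g,\nabla g).
\]
By Lemma \ref{lem:layer} applied to $h$ and $h'$, we have $|F|\le C_1r^{-2}$ on $\Omega_r$ for some constant $C_1$. The truncation $\tilde F=F\one\{|F|\le C_1r^{-2}\}$ is adapted and periodic, and $\int\|\tilde F_t\|^2dt\le CLr^{-2}$.

Let $\hat h$ be the solution from $h_0'$ driven by $W+\int\tilde F\,dt$. On $\Omega_r$, it coincides with $h+\theta g$. By Girsanov's theorem and the Cauchy-Schwarz inequality,
\[
\PP\big(\Omega_r,\ h_{\tau/2+\cdot}\in\mathcal A\big)^2\le\PP\big(\hat h_{\tau/2+\cdot}\in\mathcal A\big)^2\le e^{CLr^{-2}}\,\PP^{n,L}_{h_0'}\big(h_{\tau/2+\cdot}\in\mathcal A\big).
\]
We average over $h_0'$ with law $\pi(\cdot\,|\,\mathcal O)$. By \eqref{eq:ball} and stationarity, the result is at most $e^{CLr^{-2}}\PP_\nu(\mathcal A)$. It remains to take $C_0=C+1$.
\end{proof}

\subsection{Stability and speed of propagation}

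Let $2L\le r^{-3}$ and set
\[
H=2C_0Lr^{-2}\le r^{-6},\qquad\rho=\frac{1}{\Theta\sqrt H}\le r,\qquad\hat\rho=\max\{\rho,\ep\}.
\]
A solution with period $L$ or $2L$ is called \emph{good} if the corresponding event $\Omega_r$ holds, $\osc_r(h_0)\le\eta_0$, and $h_{\tau/2+\cdot}\in\mathcal E_H$. By Propositions \ref{prop:diss} and \ref{prop:gir}, a solution with deterministic data such that $\osc_r(h_0)\le\eta_0$ is good with overwhelming probability. By Lemmas \ref{lem:reg} and \ref{lem:layer}, a good solution is $\rho^{-1}$-regular on $[\tau,T]$ and satisfies
\begin{equation}\label{eq:crude}
|h_t-h_0|\le4r^{-15},\qquad t\le T.
\end{equation}

\begin{proposition}\label{prop:stab}
Let $h$ and $h'$ be good solutions in one of the following situations.
\begin{enumerate}
\item[(A)] Both have period $L$ and the same noise, and $U=\ep\Z$.
\item[(B)] They have periods $L\ge24$ and $2L$, their noises agree on $(-L/2,L/2]$, and $U=\ep\Z\cap[-L/3,L/3]$.
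\end{enumerate}
Let $w(x)=e^{|x|/\hat\rho}$. Let $\partial$ be the part of $[0,T]\times U$ where $t=0$ or $\dist(x,\ep\Z\setminus U)<3\hat\rho$. Then
\[
\sup_{[0,T]\times U}\frac{|h-h'|}{w}\le\exp\Big(\frac{C}{\rho\hat\rho}\Big)\,\sup_\partial\frac{|h-h'|}{w}.
\]
\end{proposition}

\begin{proof}
Primes denote the objects attached to $h'$. Suppose first that $\ep\le\rho$. In case (B), $\cH'-\cH$ is bounded by $2r^{-\delta}$ and solves the heat equation on $[-1,T]\times(-L/2,L/2]$. Hence $|X'-X|\le Cr^{-\delta}\le\Theta$ on $[0,T]\times U$. In case (A), $X'=X$.

We cut $[0,\tau]$ at the multiples of $\rho^2$, and take $b=\bar u+\bar u'$ and $a=(u-\bar u)+(u'-\bar u')$. On each piece $J$, the field $b$ is $(\eta,\rho)$-small by Lemma \ref{lem:small}(1). By Lemma \ref{lem:layer}, $[a]_J\le\eta/3$ on the first piece. On the other pieces $|a|\le\eta/(3\rho)$, so that $[a]_J\le\eta$.

On $[\tau,T]$, we take $b=u+u'$ and $a=0$, and use the partition of Lemma \ref{lem:small}(2). There are at most $C\rho^{-2}$ intervals in total. The claim follows by applying Proposition \ref{prop:lin} on each of them in turn.

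Suppose now that $\ep>\rho$. Applying \eqref{eq:reg} and \eqref{eq:gauss} to a single site gives $|u_t|\le2\Theta\ep^{\alpha-1}+m(t)\le\rho^{-1}+m(t)$ for $t\ge\tau$. The same argument bounds $\bar u$, and then Lemma \ref{lem:layer} bounds $u$ on $[0,\tau]$. Altogether,
\begin{equation}\label{eq:sup}
\int_0^T\sup_x|u_t(x)|^2dt\le C\rho^{-2},
\end{equation}
and likewise for $u'$. On $U$, the difference $g=h-h'$ satisfies
\[
|\partial_tg(x)|\le C\big(\ep^{-2}+\ep^{-1}\sup|u_t+u_t'|\big)\max_{|y-x|\le\ep}|g(y)|.
\]
Gronwall's lemma concludes.
\end{proof}

From now on, $L$ is a power of two whenever we work on the line. Given a lattice height $f$ and a noise $W$ on $\ep\Z$, let $h^L$ be the solution with period $L$ which starts from $f^L$ and whose noise agrees with $W$ on $(-L/2,L/2]$.

\begin{corollary}\label{cor:speed}
There is a constant $L_0$ with the following property. Let $L\ge L_0$, $r=(2L)^{-\kappa}$ and $\osc_r(f;[-L,L])\le\eta_0/2$. Then, with overwhelming probability, $h^L$ and $h^{2L}$ are good and
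\[
|h^L-h^{2L}|\le e^{-L/20}\qquad\text{on }[0,T]\times[-L/4,L/4].
\]
\end{corollary}

\begin{proof}
We have $2L\le r^{-3}$ since $\kappa\ge1/3$. Periodization at most doubles $\osc_r$, so both solutions are good with overwhelming probability. Because $\kappa<1/2$,
\begin{equation}\label{eq:oL}
\rho^{-1}=\Theta\sqrt H\le CL^{1/2+\kappa+205\delta}=o(L).
\end{equation}
The two solutions agree on $U$ at time $0$. By \eqref{eq:crude} and Proposition \ref{prop:stab}(B), for $|x|\le L/4$ their difference is at most
\[
Cr^{-15}\exp\Big\{\frac{1}{\hat\rho}\Big(\frac C\rho-\frac L3+\frac L4\Big)\Big\}.
\]
Since $\hat\rho\le1$, this is less than $e^{-L/20}$ for large $L$.
\end{proof}

\section{Convergence and identification of the limit}\label{sec:limit}

Fix $A\ge1$. Let $\mathrm d$ be the bounded Lipschitz distance between laws of paths restricted to $[0,T]\times[-A,A]$. This metric is complete. It suffices to prove convergence with respect to $\mathrm d$ for all $T$ and $A$.

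\subsection{The torus}

We approximate the initial height by a conditioned Brownian path. This idea appears in \cite{Y1}, where a comparison principle plays the role of Proposition \ref{prop:stab}.

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Fix $f\in\mathcal C_L$ and $\gamma>0$. Choose $r$ so small that $2L\le r^{-3}$, $\osc_r(f)<\eta_0$, and solutions with $\osc_r(h_0)\le\eta_0$ are good with probability at least $1-\gamma/8$. For $f',f''\in\mathcal C_L$, we have $\sup|f'-f''|/w\le C\sup_{[0,L]}|f'-f''|$. By Proposition \ref{prop:stab}(A), there is a ball $\mathcal O$ centered at $f$, for the uniform norm on $[0,L]$, such that
\begin{equation}\label{eq:equi}
\mathrm d\big(\PP^{n,L}_{f'},\PP^{n,L}_{f''}\big)\le\gamma\qquad\text{for all $n$ and all lattice heights }f',f''\in\mathcal O.
\end{equation}

The Wiener measure started at $f(0)$ gives positive mass to $\mathcal O$. We can choose the radius so that the boundary has mass zero. Let $\mathbb Q^n$ be the law of the solution with $u_0\sim\mu$ and $h_0(0)=f(0)$, conditioned on $h_0\in\mathcal O$. By Corollary \ref{cor:stat}, $\mathbb Q^n$ converges. If $f_n\to f$, then \eqref{eq:equi} gives $\mathrm d(\PP^{n,L}_{f_n},\mathbb Q^n)\le\gamma$ for large $n$. As $\gamma$ is arbitrary, $(\PP^{n,L}_{f_n})_n$ is a Cauchy sequence.

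By \eqref{eq:equi} again, the limit $\bP^L_f$ depends only on $f$ and is continuous in $f$. The convergence holds along every sequence $f_n\to f$. By the extended continuous mapping theorem, it therefore extends to random data, and the Markov property passes to the limit. Taking stationary data shows that $(\bP^L_f)$ disintegrates $\bP^L_{\rm st}$. This determines $\bP^L_f$ for almost every Brownian path $f$. Uniqueness follows, since the Wiener measure has full support among heights vanishing at $0$.
\end{proof}

\subsection{The line}

\begin{proof}[Proof of Theorem \ref{thm:line}]
(1) If $\omega_\kappa(f,L)\le\eta_0/2$ and $L\geq L_0$, Corollary \ref{cor:speed} applies to $L,2L,4L,\dots$ By the Borel-Cantelli lemma, $h^L$ converges locally uniformly, almost surely. The limit $h$ solves \eqref{eq:model}. With overwhelming probability in $r=(2L)^{-\kappa}$,
\begin{equation}\label{eq:close}
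|h-h^L|\le Ce^{-L/20}\qquad\text{on }[0,T]\times[-L/4,L/4].
\end{equation}
For fixed $n$ and large $L$, we have $\rho<\ep$. The growth condition then follows from \eqref{eq:sup}, \eqref{eq:oL} and \eqref{eq:close}.

Let $h,h'$ be two solutions satisfying the growth condition. For $R\in\N$, set
\[
\phi(t)=C_n\Big(1+\max_{|x|\le R}(|u_t|+|u_t'|)\Big),\qquad D_i(t)=\max_{|x|\le i\ep}|u_t-u_t'|.
\]
For a suitable $C_n$, we have $D_{nR}\le\phi$, and $D_i(t)\le\int_0^t\phi D_{i+1}$ for $i<nR$. Also $\int_0^T\phi^2=o(R^2)$, and thus $\int_0^T\phi=o(R)$. Iterating gives $D_i\le o(R^2)\,o(R)^N/N!$ with $N=nR-1-i$. This tends to $0$ as $R\to\infty$. Hence $u=u'$ and $h=h'$.

(2) By \eqref{eq:close}, for all $n$ and all lattice heights $f\in\mathcal U_\kappa$,
\begin{equation}\label{eq:approx}
\mathrm d\big(\PP^n_f,\PP^{n,L}_{f^L}\big)\le C/L\qquad\text{if }L\ge\max\{L_0,4A\}\text{ and }\omega_\kappa(f,L)\le\eta_0/2.
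\end{equation}
Let $f_n\to f$ be as in the statement. For each $L$, we have $\PP^{n,L}_{f_n^L}\to\bP^L_{f^L}$ by Theorem \ref{thm:torus}. Since \eqref{eq:approx} is uniform in $n$, the limits of $\PP^n_{f_n}$ and of $\bP^L_{f^L}$ exist and coincide.

By \eqref{eq:interp}, the bound \eqref{eq:approx} also holds for $\mathrm d(\bP_f,\bP^L_{f^L})$ when $\omega_\kappa(f,L)\le\eta_0/12$. For random data satisfying \eqref{eq:random}, these conditions hold with probability close to one for large $L$, uniformly in $n$. They also hold for the limiting data, as $\omega_\kappa(\cdot,L)$ is lower semicontinuous. This reduces Remark \ref{rk:random} to the periodic case.

(3) Let $f\in\mathcal U$, let $f_n$ be its interpolations, and let $h^n$ be the corresponding solutions. Fix $t\in(0,T]$ and $\gamma\in(0,1)$. For a large dyadic $R$, let $L$ be the smallest power of two above $R^\gamma$, and let $r=(2L)^{-\kappa}$. For $L'\ge L$, we have $(2L')^{-\kappa}\le(R+L')^{-\gamma/4}$. Since $\sup_n\omega_{\gamma/4}(f_n,R)\le\eta_0/2$, Corollary \ref{cor:speed} applies at all scales $L'\ge L$ to $f_n(x+\cdot)$, for each integer $|x|\le R$. So does \eqref{eq:close}.

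Under $\PP_\nu$ with $|\nu|\le1/r$, the height at a fixed time has $\osc_{r^8}>\sqrt r$ with probability at most $\exp(-cr^{-7})$. By Proposition \ref{prop:gir}, \eqref{eq:close} and a union bound over $x$,
\[
\sup_n\PP\big(\osc_{r^8}(h^n_t;[-R,R])>2\sqrt r\big)\le C_\gamma/R .
\]
We have $r^8\ge cR^{-4\gamma}$. Summing over dyadic $R$ shows that $(h^n_t)_n$ satisfies \eqref{eq:random} with exponent $5\gamma$. As $\gamma$ is arbitrary, $\bP_f(h_t\in\mathcal U)=1$.

By the uniqueness in (1), the conditional law of $h^n_{t+\cdot}$ given the past is $\PP^n_{h^n_t}$. By the argument given above for random data, this kernel converges in law to $\bP_{h_t}$, jointly with $h^n$. This proves the Markov property.
\end{proof}

\subsection{The limiting equation}

\begin{proof}[Proof of Theorem \ref{thm:eq}]
Take $\varphi$ to be $\R^K$-valued, and let $\langle\cdot,\varphi\rangle$ denote the pairing over $\ep\Z$. For $\lambda\in\ep\N$ with $\lambda\le1/2$, the centering in $\cG^\lambda$ does not depend on the period. By \eqref{eq:model},
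\[
\mathcal R:=\langle h_t-h_s-W_t+W_s,\varphi\rangle-\int_s^t\Big(\frac12\langle h_\sigma,\Delta\varphi\rangle+\langle\cG^\lambda_\sigma,\varphi\rangle\Big)d\sigma=\int_s^t\langle\cG^\ep_\sigma-\cG^\lambda_\sigma,\varphi\rangle\,d\sigma .
\]
Let $\lambda$ be small and take $r$ comparable to $\lambda^{1/30}$. On the line, take it of the form $(2L)^{-\kappa}$. For $|\nu|\le1/r$, \eqref{eq:BG1} with $p=H$ gives $\|\mathcal R\|_H\le C_\varphi r^4$ under $\PP_\nu$. Thus $\PP_\nu(|\mathcal R|>r)\le e^{-H}$.

Since $s\ge\tau/2$, Proposition \ref{prop:gir} shows that $|\mathcal R|\le r$ with overwhelming probability for the periodic solution, uniformly in large $n$. On the line, replacing $h^L$ by $h$ changes the first expression for $\mathcal R$ by at most $C_\varphi r^{-75}e^{-L/20}$, by \eqref{eq:crude} and \eqref{eq:close}. In both cases $|\mathcal R|\le2r$ with overwhelming probability.

We now let $n\to\infty$ along a subsequence on which $(h,W)$ converges in law, with $\lfloor n\lambda\rfloor/n$ in place of $\lambda$. The independence of the increments of $W$ from the past is preserved. The $k$-th component of the centering converges to $\lambda^{-1}\sum_i\Gamma^k_{i,i}$, so the first expression for $\mathcal R$ passes to the limit. Letting $\lambda\to0$ concludes the proof.
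\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:lin}}\label{app:lin}

We treat $v=\nabla g$ as a controlled rough path in the space variable, following \cite{Gub,Hai}. We then localize by an absorption argument as in \cite{Sim}.

The change of variables $(t,x)\mapsto(\rho^2t,\rho x)$, with $a$, $b$ and $X$ multiplied by $\rho$, preserves \eqref{eq:lin}, Definition \ref{def:small} and $[a]_J$. We may therefore assume that $\rho=1$ and $J=[0,t_0]$, with an arbitrary mesh $\ep\le1$. Now $\eta\le1$ is a free parameter. Set
\[
\vartheta_t(\lambda)=\eta\lambda^\beta+m(t)\lambda^{2\alpha},\qquad\bar\vartheta_t(\lambda)=\eta\lambda^\alpha+m(t)\lambda^{2\alpha}.
\]
We use three elementary facts. First, for $\lambda\le2$ and $|J'|\le4\lambda^2$, H\"older's inequality gives
\begin{equation}\label{eq:A1}
\int_{J'}\vartheta_t(\lambda)\,dt\le C\eta\lambda^{2+\beta},\qquad\int_{J'}\bar\vartheta_t(\lambda)\,dt\le C\eta\lambda^{2+\alpha}.
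\end{equation}
Time integrals below are evaluated with \eqref{eq:A1}, after splitting according to the dyadic size of $\ell(t-s)$ or $\ell(s)$.

Second, let $\ep\le\lambda\le1$. An $(\eta,1)$-small field is $(\eta\lambda^\alpha,\lambda)$-small on time intervals of length at most $\lambda^2$, with the same $(X,Z)$ and with $\lambda^{2\alpha}m$ in place of $m$.

Third, suppose that $|\int_IF|\le M e^{\dist(x,I)/\ell}$ for all blocks with $|I|\le\ell=\ell(\sigma)$. Summation by parts on blocks of length comparable to $\ell$, together with \eqref{eq:heat}, gives
\begin{equation}\label{eq:A2}
|\nabla^jP_\sigma F(x)|\le C_jM\ell^{-1-j}.
\end{equation}

Let $Q_\lambda(t,x)=[t-\lambda^2,t]\times[x-\lambda/2,x+\lambda/2]$, restricted to lattice sites. We define
\begin{gather*}
R(z,z')=v(z')-v(z)-(Z(z')-Z(z))v(z),\\
N(Q_\lambda)=\lambda\sup_{Q_\lambda}|v|+\lambda^{1+\beta}\sup_{z,z'\in Q_\lambda}\frac{|R(z,z')|}{d(z,z')^\beta}.
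\end{gather*}
This quantity is finite since $d\ge\ep$.

\begin{lemma}\label{lem:sew}
Let $b$ be $(\eta,1)$-small on $Q_\lambda$, where $\ep\le\lambda\le1$. Let $I=[x,y)$ with $(t,x),(t,y)\in Q_\lambda$. Then
\begin{equation}\label{eq:sew1}
\Big|\int_IG(b_t,v_t)\Big|\le C\lambda^{-1}N(Q_\lambda)\,\bar\vartheta_t(|I|).
\end{equation}
If $\lambda=1$, then moreover
\begin{equation}\label{eq:sew2}
\Big|\int_I\big\{G(b_t,v_t)-G(X_t,v_t(x))\big\}\Big|\le CN(Q_1)\,\vartheta_t(|I|).
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{eq:sew1} follows from \eqref{eq:sew2} by scaling and the second fact above. Let $\lambda=1$ and $N=N(Q_1)$, and omit $t$. Note that $|v(z)-v(z')|\le2Nd(z,z')^\alpha$. Set
\[
\Xi(I)=\int_IG(b,v(x))+\A(I)v(x).
\]
Split $I$ into consecutive blocks $I_1,I_2$, and let $x'$ be the first site of $I_2$. By \eqref{eq:area},
\[
\Xi(I_1)+\Xi(I_2)-\Xi(I)=\int_{I_2}G\big(X,R(x,x')\big)+\int_{I_2}G\big(b-X,v(x')-v(x)\big)+\A(I_2)\big(v(x')-v(x)\big).
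\]
If $I=\{x\}$ is a single site, then
\[
\int_IG(b,v)-\Xi(I)=\ep G\big(X,R(x,\cdot)\big)(x)+\ep G\big(b-X,v-v(x)\big)(x).
\]
Both right-hand sides are bounded by $CN|I|^\alpha\vartheta(|I|)$.

We now bisect $I$ repeatedly down to single sites. Since $3\alpha\ge\alpha+\beta=1+\delta$, a block $I'$ of the resulting tree contributes at most $CN(|I'|/|I|)^{1+\delta}\vartheta(|I|)$. The blocks of generation $i$ are disjoint and have length at most $(2/3)^i|I|$. Hence $|\int_IG(b,v)-\Xi(I)|\le CN\vartheta(|I|)$. Finally, $\Xi(I)-\int_IG(X,v(x))$ obeys the same bound by Definition \ref{def:small}.
\end{proof}

\begin{lemma}\label{lem:int}
Let $\ep\le1/8$, let $b$ be $(\eta,1)$-small on $Q_1=Q_1(z_0)$, and let $g$ solve \eqref{eq:lin} there with $a=0$. If $\eta$ is small enough, then $N(Q_{1/8}(z_0))\le C\sup_{Q_1}|g|$.
\end{lemma}

\begin{proof}
Write $Q_\lambda=Q_\lambda(z_0)$, $S=\sup_{Q_1}|g|$ and $N=N(Q_1)$. We first show that, if $\ep$ is smaller than an absolute constant,
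\begin{equation}\label{eq:step}
N(Q_{1/4})\le C(S+\eta N).
\end{equation}
Let $\cI F(t)=\int_{s<t}P_{t-s}F_s\,ds$ and $F=\one_{Q_{1/2}}G(b,v)$. By \eqref{eq:sew1}, \eqref{eq:A2} and \eqref{eq:A1}, we have $|\cI F|+|\nabla\cI F|\le C\eta N$. The function $g-\cI F$ solves the heat equation on $Q_{1/2}$. Therefore $v-\nabla\cI F$ is bounded and $d$-Lipschitz on $Q_{1/4}$, with constant $C(S+\eta N)$. This gives the required bound on $|v|$.

Fix $z,z'\in Q_{1/4}$, and set $e=v(z)$ and $D=d(z,z')$. The function
\[
(Z-Z(z))e-\nabla\cI\big(\one_{Q_{1/2}}G(X,e)\big)
\]
is bounded by $C\eta N$ on $Q_1$. By \eqref{eq:Z}, it solves the heat equation on $Q_{1/3}$. It is thus $d$-Lipschitz on $Q_{1/4}$, with constant $C\eta N$. With $F^e=F-\one_{Q_{1/2}}G(X,e)$, we obtain
\[
|R(z,z')|\le|\nabla\cI F^e(z')-\nabla\cI F^e(z)|+C(S+\eta N)D.
\]
For a block $I$ of $Q_{1/2}$ with first site $y$, \eqref{eq:sew2} gives
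\[
\Big|\int_IF^e_s\Big|\le CN\big(\vartheta_s(|I|)+\eta|I|^\alpha d(z,(s,y))^\alpha\big).
\]
Let $(t,x)$ be within distance $2D$ of $z$, and let $\ell=\ell(t-s)$. By \eqref{eq:A2},
\begin{equation}\label{eq:kern}
|\nabla^jP_{t-s}F^e_s(x)|\le CN\ell^{-1-j}\big(\vartheta_s(\ell)+\eta\ell^\alpha(\ell+D)^\alpha\big),\qquad j\le3.
\end{equation}

Let $t_-$ be the smaller of the times of $z$ and $z'$. For $s\ge t_--D^2$, we use \eqref{eq:kern} with $j=1$ at $z$ and at $z'$ separately. For earlier $s$, we bound the increment from $z$ to $z'$, using $j=2$ in space and $j=3$ in time. Summing over dyadic $\ell$ and using $\beta\le2\alpha<1$, we get
\[
|\nabla\cI F^e(z')-\nabla\cI F^e(z)|\le C\eta N\Big\{\sum_{\ell\le4D}(\ell^\beta+\ell^\alpha D^\alpha)+\sum_{\ell\ge D}D\ell^{\beta-1}\Big\}\le C\eta ND^\beta .
\]
This proves \eqref{eq:step}.

Now let $N^*<\infty$ be the supremum of $N(Q_\lambda(z))$ over all $\lambda\ge\ep$ and $z$ with $Q_{8\lambda}(z)\subset Q_1$. If $\lambda/\ep$ is at most a large absolute constant, then $N(Q_\lambda(z))\le CS$, since $|v|\le2S/\ep$ and $d\ge\ep$. Otherwise, \eqref{eq:step} rescales to
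\[
N(Q_\lambda(z))\le CS+C\eta N(Q_{4\lambda}(z)).
\]
For $z'\in Q_{4\lambda}(z)$, the cylinder $Q_{\lambda/2}(z')$ enters the definition of $N^*$. Any two points of $Q_{4\lambda}(z)$ at distance at most $\lambda/4$ lie in such a cylinder. For the other pairs we use $|R|\le3\sup|v|$. Hence $N(Q_{4\lambda}(z))\le CN^*$, and $N^*\le CS+C\eta N^*$. The lemma follows for small $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
Let $U'$ be the set of sites at distance at least $3$ from $\ep\Z\setminus U$. We claim that, for $x\in U'$ and every block $I\subset U'$ containing $x$ with $|I|\le\ell(t)$,
\begin{equation}\label{eq:prod}
\Big|\int_IG(b_t,v_t)\Big|\le CSw(x)\,\ell(t)^{-1}\,\bar\vartheta_t(|I|).
\end{equation}
If $\sqrt t\le100\ep$, this follows from $|v|\le CSw/\ep$ and $\ep|b_t|\le2\bar\vartheta_t(\ep)$. Otherwise, let $\ell=\sqrt t$ and $y\in I$. On $Q_{\ell/2}(t,y)$ we have $|a|\le2\eta/\ell$, so $b+a$ is $(2\eta,\ell/2)$-small there, with the same $(X,Z)$. Lemma \ref{lem:int} gives $N(Q_{\ell/16}(t,y))\le CSw(x)$. We obtain \eqref{eq:prod} from \eqref{eq:sew1}, after cutting $I$ into a bounded number of blocks.

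Let $F=\one_{J\times U'}G(b,v)$, $g^1=\cI F$ and $j\in\{0,1\}$. By \eqref{eq:prod} and \eqref{eq:A2},
\[
|\nabla^jP_{t-s}F_s|\le CSw\times\begin{cases}\ell(t)^{-j}\,\ell(s)^{-2}\,\bar\vartheta_s(\ell(s)),&s\le t/2,\\[2pt]
\ell(t)^{-1}\,\ell(t-s)^{-1-j}\,\bar\vartheta_s(\ell(t-s)),&s>t/2.\end{cases}
\]
In the first case, we have cut blocks of length $\ell(t-s)$ into blocks of length comparable to $\ell(s)$. Integrating with \eqref{eq:A1} gives
\begin{equation}\label{eq:g1}
|g^1_t|+\ell(t)|\nabla g^1_t|\le C\eta S\,\ell(t)^\alpha w .
\end{equation}

On $J\times U'$, the function $g^0=g-g^1$ solves $(\partial_t-\frac12\Delta)g^0=G(a,\nabla g^0+\nabla g^1)$ and satisfies $|g^0|\le CSw$. We use the identity $\Delta|f|^2=2f\cdot\Delta f+|\nabla f|_*^2$ and the bound $|G(a,f)|\le C|a|_*|f|_*$. By Young's inequality,
\begin{equation}\label{eq:sub}
(\partial_t-\tfrac12\Delta)|g^0|^2+\tfrac14|\nabla g^0|_*^2\le CS^2w^2|a|_*^2+|\nabla g^1|_*^2 .
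\end{equation}

Let $\xi$ be the random walk with generator $\frac12\Delta$ started at $x$, and let $\mathcal K=\int_0^t|a_{t-s}|_*^2(\xi_s)\,ds$. The bound $[a]_J\le\eta$ and the Markov property give $\E\mathcal K^2\le2\eta^4$. Doob's inequality gives $\E\sup_{s\le1}w(\xi_s)^4\le Cw(x)^4$. We integrate the right-hand side of \eqref{eq:sub} along $(t-s,\xi_s)$. By the Cauchy-Schwarz inequality and \eqref{eq:g1}, the result has expectation at most $C\eta^2S^2w(x)^2$.

For $x\in U'$, we apply Dynkin's formula, stopping when $\xi$ leaves $U'$ or when $s=t$. At the stopping point, $|g^0|\le(B+C\eta S)w$. Hence
\[
|g^0_t(x)|^2\le C(B+\eta S)^2w(x)^2 .
\]
With \eqref{eq:g1}, this gives $S\le CB+C\eta S$. Thus $S\le CB$ for small $\eta$.

If $U=\ep\Z$, the walk runs until $s=t$. Keeping the second term of \eqref{eq:sub} then gives $\int_0^tP_{t-s}|\nabla g^0_s|_*^2\,ds\le CB^2w^2$. The same bound holds for $g^1$ by \eqref{eq:g1}. Finally, the proof of \eqref{eq:prod} showed that $\ell(t)|v_t|\le CSw$. Together these give $[\nabla g]_J(t,x)\le CBw(x)$.
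\end{proof}

\section{Proof of Lemma \ref{lem:gauss}}\label{app:gauss}

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
We have $\zeta_t=\int_{-1}^t(t-s)\nabla\nabla P_{t-s}\,dW_s$. On the Fourier mode $k\in2\pi\Z/L$ with $|k|\le\pi/\ep$, the eigenvalue of $-\Delta$ is comparable to $k^2$. The corresponding coefficients of $\cH$ and $\zeta$ therefore have variance at most $C(1+k^2)^{-1}$. Their time increments have variance at most $C\min\{|t-s|,k^{-2}\}$.

Summing over $k$, we find that $\cH$ and $Z$ have bounded variance, and increments of variance at most $C(|t-s|^{1/2}+|x-y|)$. By Kolmogorov's theorem, $\sup|\cH|$ and the two H\"older constants in \eqref{eq:gauss} have $p$-th moments at most $C_pL$.

We next show that
\begin{equation}\label{eq:areamom}
\|\A_t(I)\|_p\le C_p|I|,\qquad|I|\le1.
\end{equation}
Let $t'=t+1$. The covariance operators of $X_t$ and $\nabla\zeta_t$ are
\[
\int_0^{t'}(-\Delta)P_{2s}\,ds\le1\qquad\text{and}\qquad\int_0^{t'}s^2(-\Delta)^3P_{2s}\,ds\le2 .
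\]
Each entry of $\A_t(I)$ is a bilinear form in $(X_t,\nabla\zeta_t)$. Its kernel is bounded and supported in a square of side $C|I|$. Its variance is thus at most $C|I|^2$.

For the expectation, note that $\E[\zeta_t(x)\otimes X_t(y)]=\mathsf c(x-y)\,\mathrm{Id}$, where $\mathsf c$ is the kernel of $\int_0^{t'}s\nabla\nabla\nabla^*P_{2s}\,ds$. Its average is zero, and $\nabla^*\mathsf c$ is the kernel of
\[
\int_0^{t'}s\Delta^2P_{2s}\,ds=t'\Delta P_{2t'}-P_{2t'}+1 .
\]
By \eqref{eq:heat}, $\mathsf c$ has total variation at most $C$ over a period. Hence $|\mathsf c|\le C$ and $|\E\A_t(I)|\le C|I|$. Hypercontractivity now gives \eqref{eq:areamom}.

Call a block dyadic if it is of the form $[j2^i\ep,(j+1)2^i\ep)$. Let $M(t)$ be the maximum of $|\A_t(I)|/|I|^{2\alpha}$ over dyadic blocks $I\subset[0,L+1]$ with $|I|\le1$. By \eqref{eq:areamom}, $\E M(t)^p\le C_pL$ for $p>1/(2\delta)$.

Any block $I$ with first site $x\in[0,L)$ is a disjoint union of dyadic blocks $I_l$, at most two of each length. If $x_l$ is the first site of $I_l$, then
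\[
\A_t(I)e=\sum_l\Big\{\A_t(I_l)e+\int_{I_l}G\big(X_t,(Z_t(x_l)-Z_t(x))e\big)\Big\}.
\]
By periodicity, we may therefore take for $m_0(t)$ a constant times the sum of $M(t)$ and the product of the two H\"older constants. It follows that $\E\|m_0\|_{L^q}^p\le C_pL$ for all large $p$. Since $L\le r^{-3}$ and $p$ is arbitrary, Markov's inequality concludes the proof.
\end{proof}

\end{document}
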